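\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{uthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\PGOR{\mathbb{P}\mathrm{Gor}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\coker}{coker}

\title{Artinian Gorenstein algebras of embedding dimension four:
The Hilbert functions $H=(1,4,\ldots ,4,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
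\maketitle

\begin{abstract}
An SI sequence is a symmetric sequence $H=(1,h_1,\ldots ,h_j=1)$ for which
the first difference $\Delta H_{\le j/2}$ is an $O$-sequence. A.~Iarrobino
and H.~Srinivasan proved that the Hilbert function of a standard graded
Artinian Gorenstein algebra is an SI sequence when $h_1=4$ and $h_2\le 7$.
J.~Migliore, U.~Nagel and F.~Zanello extended this to $h_1=4$ and
$h_4\le 33$, in characteristic zero. We prove it whenever $h_1\le 4$, with
no further restriction on $H$ and over any field (Theorem~\ref{main}). In
particular, all these Hilbert functions are unimodal. With T.~Harima's
existence theorem, this determines the Gorenstein sequences of embedding
dimension four (Corollary~\ref{classify}).

The proof is an induction on the socle degree. Its tools are subsheaves of
maximal degree in the syzygy bundle, Green's restriction theorem, and the
criterion for a space of matrices to have full noncommutative rank.
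\end{abstract}

\section{Introduction}

Fix a field $K$, and let $A=R/I$ be a standard graded Artinian Gorenstein
(GA) quotient of $R=K[x_1,\ldots ,x_r]$. Write $h_i=\dim_KA_i$, and let $j$
be the \emph{socle degree}, the last degree in which $A$ is nonzero. The
Hilbert functions $H=H(A)=(h_0,\ldots ,h_j)$ of such algebras are the
\emph{Gorenstein sequences}, and $h_1$ is the \emph{embedding dimension}. We
put $\Delta H_i=h_i-h_{i-1}$ and $\Delta^2H_i=\Delta H_i-\Delta H_{i-1}$,
where $h_i=0$ unless $0\le i\le j$. Duality gives $h_i=h_{j-i}$. A sequence
with this symmetry is \emph{unimodal} if $\Delta H_i\ge 0$ for $i\le j/2$.
It is an \emph{SI sequence}, after Stanley and Iarrobino, if
\[
\Delta H_{\le j/2}=(1,\Delta H_1,\ldots ,\Delta H_{\lfloor j/2\rfloor})
\]
is an $O$-sequence, that is, the Hilbert function of a standard graded
algebra. Over an infinite field every SI sequence is a Gorenstein sequence,
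by a theorem of T.~Harima \cite{Ha}; see also \cite{MN}.

For $r\le 3$ the converse is due to R.~Stanley \cite{St1}, who deduced it
from the structure theorem of D.~Buchsbaum and D.~Eisenbud \cite{BE}.
F.~Zanello later gave an elementary proof \cite{Za}.

For each $r\ge 5$ the converse is false. Stanley found a nonunimodal
Gorenstein sequence with $r=13$ \cite{St1}, and D.~Bernstein and
A.~Iarrobino found one with $r=5$ \cite{BeI}. J.~Migliore and F.~Zanello
showed that for each $r\ge 5$ there are also unimodal Gorenstein sequences
that are not SI \cite{MZ}.

For $r=4$, A.~Iarrobino and H.~Srinivasan established the SI condition when
$h_2\le 7$ \cite[Theorem 4.2, Proposition 4.4]{IS}, and they tentatively
conjectured that it fails in general \cite[Remark 4.5]{IS}. In
characteristic zero, J.~Migliore, U.~Nagel and F.~Zanello then proved the SI
condition when $h_4\le 33$ \cite{MNZ1}, and S.~Seo and H.~Srinivasan proved
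unimodality when $h_4\le 34$ \cite{SS}. Each of these theorems requires $I$
to contain a nonzero form of degree at most four. For ideals of larger
initial degree, unimodality is known when some value of $H$ is sufficiently
small \cite{MNZ1}, and in degrees that are small compared with $j$
\cite{MNZ2}. To our knowledge the following questions, discussed in
\cite{IS,MNZ1,SS,MZ}, have remained open.
\smallskip\par
$\bullet$ Is every Gorenstein sequence of embedding dimension four unimodal?
\smallskip\par
$\bullet$ Is every Gorenstein sequence of embedding dimension four an SI
sequence?
\smallskip\par
We answer both in the affirmative.

\begin{uthm}[Theorem \ref{main}, Corollary \ref{classify}]
Over any field, the Hilbert function of a standard graded Artinian
Gorenstein algebra of embedding dimension at most four is an SI sequence.
Over an infinite field, the Gorenstein sequences with $h_1\le 4$ are
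therefore exactly the SI sequences with $h_1\le 4$.
\end{uthm}

The examples above show that four cannot be replaced by a larger number.
The theorem also proves the codimension four case of Stanley's conjecture
\cite{St2} that graded Gorenstein domains have unimodal $h$-vectors
(Corollary~\ref{higher}).

Here is the plan of the proof. From the syzygy bundle of $I$ on
$\mathbb P^3$ we define integers $e_t\ge 0$ that satisfy
\begin{equation}\label{intro1}
\Delta^2H_t\le e_t+e_{j+2-t},
\end{equation}
and that remain zero once they vanish (Proposition~\ref{eprop}). We then
show that
\begin{equation}\label{intro2}
\Delta H_n\ge \binom{n+2}{2}-\binom{n+2-e_{n+1}}{2}
\quad\text{if } e_{n+1}>0 \text{ and } 2n\le j+2
\end{equation}
(Lemma~\ref{key}). To do so we enclose $I$, in low degrees, in the module of
sections of a reflexive sheaf having few sections. We apply the induction
hypothesis to $R/(I:f)$, where $f$ is a section of least degree. The two
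inequalities give unimodality, and they force $e_t=0$ for
$t\ge\lfloor j/2\rfloor+2$. The second term in \eqref{intro1} then
disappears for $t\le j/2$, and Macaulay's inequality for $\Delta H$ follows.

Several of the ideas have antecedents. The symmetry of the minimal
resolution is used to restrict $H$ in \cite{IS}. Induction by means of $I:f$
is the method of \cite{MNZ1,SS}, where $f$ is a general linear form or a
common factor of some $I_t$. Our $e_t$ takes the place of the degree of such
a factor (Remark~\ref{gcd}). Syzygy bundles were applied to Lefschetz
properties of Artinian algebras in \cite{HMNW,BK}. We also use a known
theorem on spaces of matrices, stated below as Theorem~\ref{ncrank}.

\section{Notation and basic results}

Extension of the base field preserves both the Hilbert function and the
Gorenstein property. We therefore take $K$ to be algebraically closed, of
any characteristic, unless we say otherwise. From now on $R=K[w,x,y,z]$. All
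ideals are graded, and they are allowed to contain linear forms. We write
$\dim$ for $\dim_K$, we set $c_+=\max (c,0)$, and we agree that
$\binom{u}{v}=0$ whenever $u<v$, including when $u$ is negative.

We begin with the standard consequences of duality.

\begin{lemma}\label{dual}
Let $A=R/I$ be a GA algebra of socle degree $j$.
\begin{enumerate}[i.]
\item Let $M$ be an ideal of $A$, and let $B=A/(0:M)$. For all $i$ and all
$\ell,\ell'\in R_1$,
\[
\dim M_i=\dim B_{j-i},\qquad
\dim\{v\in M_i\mid \ell v=\ell'v=0\}=\dim (B/(\ell,\ell')B)_{j-i}.
\]
\item Let $f\in R_a$, $f\notin I$. Then $fA\cong (R/(I:f))(-a)$, and
$R/(I:f)$ is a GA algebra of socle degree $j-a$.
\item In the minimal resolution $0\to F_4\to F_3\to F_2\to F_1\to R$ of $A$,
the map $F_4\to F_3$ is isomorphic to the dual of $F_1\to R$, twisted by
$-j-4$.
\end{enumerate}
\end{lemma}
\begin{proof}
The multiplication pairings $A_i\times A_{j-i}\to A_j\cong K$ are perfect,
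and the orthogonal complement of $M_i$ is $(0:M)_{j-i}$. So $M_i$ is dual to
$B_{j-i}$, compatibly with multiplication by linear forms. This gives (i).
A nonzero ideal of $A$ has socle $A_j$, which gives (ii). Part (iii)
expresses the isomorphism $\mathrm{Ext}^4_R(A,R)\cong A(j+4)$; see
\cite[Sections 3.3, 3.6]{BH}.
\end{proof}

Given $m\ge 1$, each integer $c\ge 0$ has a unique expansion
$c=\sum_{i=1}^m\binom{k(i)}{i}$ with $k(m)>\cdots >k(1)\ge 0$. Put
\[
c^{(m)}=\sum_{i=1}^m\binom{k(i)+1}{i+1},\qquad
c_{(m)}=\sum_{i=1}^m\binom{k(i)-1}{i}.
\]
As functions of $c$, the first is strictly increasing and the second is
nondecreasing. These facts and the next theorem may be found in
\cite[Section 4.2]{BH}.

\begin{theorem}\label{MacGr}
\begin{enumerate}[i.]
\item {\rm (F.~S.~Macaulay \cite{Mac})} A sequence $(1,c_1,c_2,\ldots )$ of
nonnegative integers is an $O$-sequence if and only if
$c_{m+1}\le c_m^{(m)}$ for all $m\ge 1$.
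\item {\rm (M.~Green \cite{Gr})} If $B$ is a standard graded $K$-algebra,
$m\ge 1$, and $\ell$ is a general linear form, then
$\dim (B/\ell B)_m\le (\dim B_m)_{(m)}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{green}
Let $B$ be a graded quotient of $R$, let $1\le b\le m$, and suppose that
\begin{equation}\label{surface}
\dim B_m\le \binom{m+3}{3}-\binom{m+3-b}{3}=\sum_{i=m-b+1}^m\binom{i+2}{i}.
\end{equation}
Then
\begin{enumerate}[i.]
\item $\dim B_m-\dim B_{m-1}\le \dfrac{2\dim B_m}{m+3-b}$;
\item $\dim (B/(\ell,\ell')B)_m\le b$ for general linear forms $\ell,\ell'$.
\end{enumerate}
\end{corollary}
\begin{proof}
Expand $c=\dim B_m$ as above. The numbers $k(i)-i$ are nondecreasing in $i$,
and they are at most $2$ since $c<\binom{m+3}{m}$. So there is a $p$ with
$0\le p\le m$ such that $k(i)=i+2$ exactly for $i>p$. By \eqref{surface},
$p\ge m-b$.

A term with $i>p$ contributes $\binom{i+2}{2}$ to $c$, and it contributes
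$i+1\le\frac{2}{p+3}\binom{i+2}{2}$ to $c_{(m)}$. If there are $l$ terms with
$k(i)=i+1$, their indices are $p,p-1,\ldots ,p-l+1$, with $l\le p$. Together
they contribute $l$ to $c_{(m)}$, and they contribute
$(p+1)+\cdots +(p-l+2)\ge l(p+3)/2$ to $c$. The other terms contribute
nothing to $c_{(m)}$. Hence $c_{(m)}\le 2c/(p+3)\le 2c/(m+3-b)$. Since
$\dim B_m-\dim B_{m-1}\le\dim (B/\ell B)_m$, Green's theorem gives (i).

Applying the operation $c\mapsto c_{(m)}$ twice to the right side of
\eqref{surface} yields $b$. So (ii) follows from two applications of Green's
theorem.
\end{proof}

The next theorem is the criterion for full noncommutative rank. It comes
from the description of the null cone of tuples of matrices \cite{BD},
together with the description of their semi-invariants \cite{DW,DZ,SV}. It
holds in every characteristic. See G.~Ivanyos, Y.~Qiao and
K.~V.~Subrahmanyam \cite[Sections 1.2, 1.3]{IQS}, who also give a
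constructive proof. For $\mathcal B\subset\Hom_K(X,Y)$ and $X'\subset X$, we
write $\mathcal B(X')$ for the span of the images of $X'$ under the members
of $\mathcal B$.

\begin{theorem}\label{ncrank}
Let $X,Y$ be vector spaces of the same finite dimension, and let
$\mathcal B\subset\Hom_K(X,Y)$ be a linear subspace. Suppose that
$\dim\mathcal B(X')\ge\dim X'$ for every subspace $X'\subset X$. Then, for
some $\kappa\ge 1$, there is a $\kappa\times\kappa$ matrix with entries in
$\mathcal B$ that defines an isomorphism $X^\kappa\to Y^\kappa$.
\end{theorem}

Here and below, the exponent $\kappa$ denotes a direct sum of $\kappa$
copies.

\begin{corollary}\label{matrix}
Let $N$ be a graded $R$-module, finitely generated by elements of degree
$i$. Suppose that
\[
\dim (N_i/X')\ge\dim (N_{i+1}/R_1X')
\quad\text{for every subspace } X'\subset N_i .
\]
Then there is a $\kappa\ge 1$ such that, for a general $\kappa\times\kappa$
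matrix $L$ of linear forms, the map $L:N_k^\kappa\to N_{k+1}^\kappa$ is
surjective for all $k\ge i$.
\end{corollary}
\begin{proof}
Taking $X'=0$ shows that $c=\dim N_i-\dim N_{i+1}\ge 0$. Let $X=N_i$ and
$Y=N_{i+1}\oplus K^c$. Let $\mathcal B$ consist of the maps
$v\mapsto (\ell v,\theta (v))$ with $\ell\in R_1$ and
$\theta\in\Hom_K(X,K^c)$. For $X'\ne 0$ we have
$\mathcal B(X')=R_1X'\oplus K^c$, which has dimension at least $\dim X'$ by
hypothesis. Apply Theorem~\ref{ncrank} and project $Y^\kappa$ onto
$N_{i+1}^\kappa$. We obtain a matrix $L$ with $LN_i^\kappa=N_{i+1}^\kappa$,
and this is an open condition on $L$. Multiplying the equality by $R_{k-i}$
gives the assertion in degree $k$.
\end{proof}

\section{Syzygy bundles on $\mathbb P^3$, and ideals of Gorenstein algebras}

Section~\ref{sheafsec} contains two elementary lemmas on sheaves. In
Section~\ref{syzsec} we define the integers $e_t$, prove \eqref{intro1}, and
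construct the sheaf whose sections enclose $I$ (Proposition~\ref{eprop}). In
Section~\ref{shrinksec} we bound the loss of dimension when certain
subspaces of $A$ are multiplied by $R_1$ (Proposition~\ref{shrink}).

\subsection{Degrees and sections of sheaves}\label{sheafsec}

Sheaves are coherent, and $\cO=\cO_{\mathbb P^3}$. The \emph{degree} of a
sheaf on $\mathbb P^3$ is its first Chern class, regarded as an integer. It
is additive in exact sequences and nonnegative on torsion sheaves, and it
vanishes on sheaves supported in codimension at least two. A torsion-free
sheaf $\cQ$ is locally free outside a closed set of codimension at least
two, so $\deg\cQ^\vee=-\deg\cQ$. A subsheaf is \emph{saturated} if the
quotient by it is torsion-free. Passing from a subsheaf to its saturation
preserves the rank and does not lower the degree. A saturated subsheaf of a
reflexive sheaf is reflexive, and a reflexive sheaf of rank one on
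$\mathbb P^3$ is a line bundle \cite[Section 1]{Hart}. We call a sheaf
\emph{generically generated} if its global sections generate it on a dense
open set.

\begin{definition}
For a vector bundle $\cF$ on $\mathbb P^3$, let $\pi (\cF)$ be the supremum
of the degrees of its subsheaves, the zero subsheaf included.
\end{definition}

This is the greatest height of the Harder--Narasimhan polygon of $\cF$. We
need only the following properties.

\begin{lemma}\label{pi}
The number $\pi (\cF)$ is finite, and hence is attained. Moreover:
\begin{enumerate}[i.]
\item If $0\to\cF'\to\cF\to\cF''\to 0$ is an exact sequence of vector
bundles, then $\pi (\cF')\le\pi (\cF)\le\pi (\cF')+\pi (\cF'')$.
\item $\pi\left(\bigoplus_k\cO (c_k)\right)=\sum_k(c_k)_+$.
\item $\pi (\cF^\vee)=\pi (\cF)-\deg\cF$.
\end{enumerate}
\end{lemma}
\begin{proof}
A subsheaf of $\cF$ is an extension of a subsheaf of $\cF''$ by a subsheaf
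of $\cF'$, which proves (i). A nonzero subsheaf of $\cO (c)$ has degree at
most $c$. So (i) gives the upper bound in (ii), and the sum of the positive
summands attains it. Every vector bundle embeds in a sum of line bundles, so
$\pi$ is finite.

For (iii), choose a saturated subsheaf $\cS\subset\cF$ of degree
$\pi (\cF)$. Then $(\cF/\cS)^\vee\subset\cF^\vee$ has degree
$\pi (\cF)-\deg\cF$. This gives one inequality, and exchanging $\cF$ with
$\cF^\vee$ gives the other.
\end{proof}

The next bound is proved by restriction to a line, in the manner of the
Le~Potier--Simpson estimate \cite[Section 3.3]{HL}. It needs no hypothesis
on the characteristic.

\begin{lemma}\label{sections}
Let $\cQ$ be a torsion-free, generically generated sheaf on $\mathbb P^3$,
and let $\nu=\deg\cQ (1)$. Then $\nu\ge 0$, and for all $i\ge 0$,
\[
h^0(\cQ (-1-i))-h^0(\cQ (-2-i))\le\binom{\nu-i}{2}.
\]
\end{lemma}
\begin{proof}
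Choose a general plane $\Pi$ and a general line $\Lambda\subset\Pi$. The
restriction $\cQ|_\Pi$ is torsion-free. Indeed, an embedding of $\cQ$ in a
vector bundle remains injective on any plane that contains no associated
point of the cokernel. The line $\Lambda$ lies in the locus where $\cQ$ is
locally free, and it meets the locus where $\cQ$ is generated by its global
sections. Hence $\cQ (1)|_\Lambda\cong\bigoplus_k\cO_\Lambda (c_k)$, with all
$c_k\ge 1$ and $\sum c_k=\nu$. In particular $\nu\ge 0$.

We have $h^0(\cQ|_\Pi (-p))=0$ for $p\gg 0$. The restriction sequences for
$\Pi\subset\mathbb P^3$ and $\Lambda\subset\Pi$ therefore give
\begin{align*}
h^0(\cQ (-1-i))-h^0(\cQ (-2-i))&\le h^0(\cQ|_\Pi (-1-i))
\le\sum_{p\ge i}h^0(\cQ|_\Lambda (-1-p))\\
&=\sum_k\sum_{p\ge i}(c_k-1-p)_+=\sum_k\binom{c_k-i}{2}.
\end{align*}
The last sum is at most $\binom{\nu-i}{2}$, because
$\sum_k(c_k-i)_+\le (\nu-i)_+$ and
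$\binom{u}{2}+\binom{v}{2}\le\binom{u+v}{2}$ for $u,v\ge 0$.
\end{proof}

\subsection{The syzygy bundle and $\Delta^2H$}\label{syzsec}

Let $A=R/I$ be a GA algebra of socle degree $j$, with Hilbert function $H$.
Since $A$ has finite length, its minimal resolution sheafifies to an exact
sequence
\[
0\to\cF_4\to\cF_3\to\cF_2\to\cF_1\to\cO\to 0
\]
of sums of line bundles. The \emph{syzygy bundle} is
$\cE=\ker (\cF_1\to\cO)$. By Lemma~\ref{dual}(iii) we have
$\cF_4\cong\cO (-j-4)$ and $\cF_3\cong\cF_1^\vee (-j-4)$, and the cokernel of
$\cF_4\to\cF_3$ is $\cE^\vee (-j-4)$. Thus there is an exact sequence of
vector bundles
\begin{equation}\label{middle}
0\to\cE^\vee (-j-4)\to\cF_2\to\cE\to 0.
\end{equation}

\begin{definition}\label{edef}
For $t\ge 0$ we set
\[
\delta_t=\pi (\cF_1(t+1))-\pi (\cE (t+1)),\qquad e_t=t+1-\delta_t.
\]
\end{definition}

By Lemma~\ref{pi}(i), both $\delta_t$ and $e_t$ lie between $0$ and $t+1$.

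\begin{proposition}\label{eprop}{\sc Properties of $e_t$.}
\begin{enumerate}[i.]
\item For $0\le t\le j+2$ we have $\Delta^2H_t\le e_t+e_{j+2-t}$.
\item For each $t\ge 0$ there are a reflexive sheaf $\cG$, possibly zero,
and a morphism $\cG\to\cO$ with the following properties. The sheaf
$\cG (t)$ is generically generated, and $\deg\cG (t+1)=\delta_t$. For every
$i\le t$ the map $H^0(\cG (i))\to R_i$ is injective, and its image contains
$I_i$.
\item If $e_t=0$, then $e_{t+1}=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with (i). Put $u=t+1$ and $u'=j+3-t$. Both are positive, and
$u+u'=j+4$. The second difference of the Hilbert function of $R(-c)$ in
degree $t$ is $(u-c)_+=\pi (\cO (u-c))$. Also $\cF_3(u)\cong\cF_1(u')^\vee$
and $\cF_4(u)\cong\cO (-u')$. So the resolution of $A$ gives
\[
\Delta^2H_t=u-\pi (\cF_1(u))+\pi (\cF_2(u))-\pi (\cF_1(u')^\vee).
\]
By \eqref{middle}, $\pi (\cF_2(u))\le\pi (\cE (u))+\pi (\cE (u')^\vee)$.
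Using Lemma~\ref{pi}(iii) and $\deg\cF_1(u')-\deg\cE (u')=u'$, we obtain
\begin{align*}
\Delta^2H_t&\le e_t+\pi (\cE (u')^\vee)-\pi (\cF_1(u')^\vee)\\
&=e_t+u'+\pi (\cE (u'))-\pi (\cF_1(u'))=e_t+e_{j+2-t}.
\end{align*}

We turn to (ii). Write $\cF_1=\cF'\oplus\cF''$, where $\cF'$ corresponds to
the minimal generators of $I$ of degree at most $t$, and $\cF''$ to the
others. Then
\[
\pi (\cF_1(t+1))=\deg\cF'(t+1),\qquad \pi (\cF''(t+1))=0.
\]
Choose $\cS\subset\cE$ with $\deg\cS (t+1)=\pi (\cE (t+1))$. The sheaf
$\cS/(\cS\cap\cF')$ embeds in $\cF''$, so replacing $\cS$ by $\cS\cap\cF'$
does not lower $\deg\cS (t+1)$. We may thus assume $\cS\subset\cF'$. The
saturation of $\cS$ in $\cF'$ still lies in $\cE$, because $\cO$ is
torsion-free. So we may assume also that $\cG_0=\cF'/\cS$ is torsion-free.

Now $\cG_0(t)$ is globally generated, $\deg\cG_0(t+1)=\delta_t$, and
$\cF'\to\cO$ factors through $\cG_0$. Let $\cG=\cG_0^{\vee\vee}$, with the
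induced map to $\cO$. It contains $\cG_0$, and it agrees with $\cG_0$ outside
a closed set of codimension at least two. So $\cG (t)$ is generically
generated and $\deg\cG (t+1)=\delta_t$.

Let $i\le t$. The image of $H^0(\cG (i))$ in $R_i$ contains that of
$H^0(\cF'(i))$, which is $I_i$. Suppose that a nonzero section of $\cG (i)$
maps to zero in $R_i$. It generates a subsheaf $\mathcal L\cong\cO (-i)$ of
$\cG$. The inverse image $\cS'$ of $\mathcal L\cap\cG_0$ in $\cF'$ is then
contained in $\cE$, and
\[
\deg\cS'(t+1)=\deg\cS (t+1)+(t+1-i)>\pi (\cE (t+1)).
\]
This contradiction proves (ii).

For (iii), carry out the construction above with $t+1$ in place of $t$. The
sheaf $\cF'$ now corresponds to the generators of degree at most $t+1$, so it
still satisfies $\pi (\cF_1(t+1))=\deg\cF'(t+1)$. Therefore
\[
\delta_t\le\deg\cF'(t+1)-\deg\cS (t+1)=\deg\cG_0(t+1)
=\delta_{t+1}-\rk\cG_0 .
\]
If $e_t=0$, then $\delta_t=t+1>0$, so the torsion-free sheaf $\cG_0$ is
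nonzero. Hence $\delta_{t+1}\ge t+2$, which means that $e_{t+1}=0$.
\end{proof}

\begin{remark}\label{gcd}
If $I_t$ is nonzero and has a common factor of degree $a$, then the subsheaf
$\cE\cap\cF'$ shows that $e_t\ge a$. For a common factor, the analogue of
\eqref{intro2} comes from \cite[Lemma 2.4]{MNZ1}. But $e_t$ may be positive
when there is no common factor. For instance, if the generators of $I$ of
degree at most $t$ are two coprime forms of degrees $a$ and $b$, then the
zero subsheaf shows that $e_t\ge a+b-t-1$.
\end{remark}

\subsection{Subspaces that shrink under multiplication}\label{shrinksec}

\begin{proposition}\label{shrink}
Let $A=R/I$ be a GA algebra of socle degree $j$. Let $n,d,\nu$ be integers
satisfying
\[
2n\le j+2,\qquad d\ge 3,\qquad \nu\ge 0,\qquad d+\nu\le n+1,
\]
and let $W\subset A_{n-1}$ be a subspace. Then
\[
\dim W-\dim R_1W\le d\nu
\]
in each of the following two cases.
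\begin{enumerate}[i.]
\item $\dim W\le (d-2)\binom{\nu+1}{2}$.
\item $\nu<d$, and there is a form $f$ of degree $a=n+2-d$ such that $W$
contains $(fA)_{n-1}$ with codimension at most $\binom{\nu}{3}$, and such
that either $f\in I$ or $H(R/(I:f))$ is unimodal.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (i). Let $M$ be the ideal of $A$ generated by $W$, and let
$B=A/(0:M)$. Put $m=j-n+1$ and $b=d-2$. By Lemma~\ref{dual}(i),
$\dim B_m=\dim W$ and $\dim B_{m-1}=\dim R_1W$. We have
$m\ge n-1\ge b+\nu$. So each of the $b$ terms on the right of
\eqref{surface} is at least $\binom{\nu+3}{2}$, and \eqref{surface} holds.
Corollary~\ref{green}(i) gives
\[
\dim W-\dim R_1W\le\frac{(d-2)\nu (\nu+1)}{\nu+3}\le d\nu .
\]

Now assume (ii). We will show that a loss of more than $d\nu$ dimensions
would be followed by further losses in the next several degrees, with a
total too large to be compatible with the Hilbert function of $fA$. Note that
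$\nu+1\le a\le n-1$. Put
\[
\eta=\lfloor\nu/2\rfloor+1,\qquad \beta=2d+\eta-2 .
\]
Then $\nu/2<\eta\le\nu/2+1$, and $\eta\le a$. Since $\nu<d$, we have
\begin{equation}\label{numer}
\frac1\eta\binom{\nu}{3}+\frac{(\eta-1)\beta}{2}
\le\frac{\nu^2}{3}+\frac{\nu}{4}\left(2d+\frac\nu2\right)
=\frac{d\nu}{2}+\frac{11\nu^2}{24}\le d\nu .
\end{equation}

\smallskip\noindent{\bf Step 1: An extremal subspace.}
Among the subspaces $U$ with $(fA)_{n-1}\subset U\subset W$, choose one that
maximizes $\rho=\dim U-\dim R_1U$. It suffices to prove $\rho\le d\nu$, so
suppose that $\rho>d\nu$. Let $M$ be the ideal of $A$ generated by $U$, and
put $\mu_k=\dim M_k$. Since $a\le n-1$, we have $(fA)_k\subset M_k$ for all
$k\ge n-1$. Since $n-1-a=d-3$, we also have
\begin{equation}\label{musize}
\mu_{n-1}\le\dim (fA)_{n-1}+\binom{\nu}{3}\le\binom d3+\binom\nu3 .
\end{equation}

Let $N=M/(fA)_{\ge n-1}$, a module generated in degree $n-1$. If
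$(fA)_{n-1}\subset U'\subset U$, then the choice of $U$ gives
\[
\dim (U/U')\ge\dim (R_1U/R_1U').
\]
This is the hypothesis of Corollary~\ref{matrix} for $N$. So there is a
$\kappa\ge 1$ such that a general $\kappa\times\kappa$ matrix $L$ of linear
forms satisfies
\begin{equation}\label{onto}
M_k^\kappa=(fA)_k^\kappa+LM_{k-1}^\kappa\quad\text{for all } k\ge n.
\end{equation}

\smallskip\noindent{\bf Step 2: A bound on second differences.}
We claim that
\begin{equation}\label{concave}
\mu_k-2\mu_{k-1}+\mu_{k-2}\le\beta
\quad\text{if } n+1\le k\le n+\eta-1\text{ and }\mu_{k-2}\le\mu_{n-1}.
\end{equation}
Fix such a $k$. For a matrix $L$ as above and a linear form $\ell$, consider
the maps
\[
M_{k-2}^\kappa\xrightarrow{\ \varphi\ }
M_{k-1}^\kappa\oplus M_{k-1}^\kappa\xrightarrow{\ \psi\ }M_k^\kappa,
\]
where $\varphi (v)=(\ell v,-Lv)$ and $\psi (v',v'')=Lv'+\ell v''$. Since
$\ell$ commutes with $L$, we have $\psi\varphi=0$. Thus
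$\rk\varphi+\rk\psi\le 2\kappa\mu_{k-1}$, that is,
\begin{equation}\label{euler}
\kappa (\mu_k-2\mu_{k-1}+\mu_{k-2})\le\dim\ker\varphi+\dim\coker\psi .
\end{equation}
We bound the two terms on the right for a general pair $(L,\ell)$. These
pairs form an affine space. By semicontinuity, an upper bound on the
dimension of a kernel or cokernel holds for the general pair as soon as it
holds for one pair.

By \eqref{onto} and the inclusion $(fA)_{k-1}\subset M_{k-1}$, multiplication
by $f$ induces a surjection
\[
\bigl(R^\kappa/(LR^\kappa+\ell R^\kappa)\bigr)_{k-a}\longrightarrow
\coker\psi .
\]
When $L=\ell'\cdot\mathrm{Id}$, with $\ell,\ell'$ independent, the source has
dimension $\kappa (k-a+1)$. So for a general pair the source has at most
this dimension, and
\begin{equation}\label{cokerbd}
\dim\coker\psi\le\kappa (k-a+1)\le\kappa (d+\eta-2).
\end{equation}

To bound the kernel, let $B=A/(0:M)$ and $m=j-k+2$. The existence of $k$
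implies $\eta\ge 2$, so $\nu\ge 2$ and $\eta\le\nu$. Hence
\[
m\ge 2n-k\ge n+1-\eta\ge d+\nu-\eta\ge d .
\]
Put $c=m+3-d$. Then $c\ge\nu+3-\eta>\nu/2$. Using $\nu<d$ and
\eqref{musize}, we find
\[
\binom{d+c}{3}-\binom c3\ge\binom d3+c\binom d2\ge\binom d3+\binom\nu3
\ge\mu_{n-1}\ge\mu_{k-2}=\dim B_m .
\]
So \eqref{surface} holds with $b=d$. By Corollary~\ref{green}(ii) and
Lemma~\ref{dual}(i), the subspace of $M_{k-2}$ killed by two general linear
forms $\ell,\ell'$ has dimension at most $d$. Therefore
\begin{equation}\label{kerbd}
\dim\ker\varphi\le\kappa d
\end{equation}
for the pair $(\ell'\cdot\mathrm{Id},\ell)$, and hence for a general pair.
Substituting \eqref{cokerbd} and \eqref{kerbd} in \eqref{euler} proves
\eqref{concave}.

\smallskip\noindent{\bf Step 3: Comparison with $fA$.}
We show by induction on $i$ that
\begin{equation}\label{drops}
\mu_{n-1+i}-\mu_{n+i}\ge\rho-i\beta\quad\text{for } 0\le i\le\eta-1 .
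\end{equation}
For $i=0$ this is the definition of $\rho$. Let $1\le i\le\eta-1$, and
suppose that \eqref{drops} holds for all smaller indices. Summing, and using
\eqref{numer} and $\rho>d\nu$, we have
\[
\mu_{n-1}-\mu_{n-1+p}\ge p\left(\rho-\frac{(p-1)\beta}{2}\right)\ge 0
\quad\text{for } 0\le p\le i .
\]
The case $p=i-1$ shows that \eqref{concave} applies with $k=n+i$. It gives
\[
\mu_{n-1+i}-\mu_{n+i}\ge (\mu_{n-2+i}-\mu_{n-1+i})-\beta\ge\rho-i\beta ,
\]
which proves \eqref{drops}. Adding all $\eta$ inequalities and using
\eqref{numer} again, we obtain
\begin{equation}\label{toomuch}
\mu_{n-1}-\mu_{n-1+\eta}\ge\eta\left(\rho-\frac{(\eta-1)\beta}{2}\right)
>\binom\nu3 .
\end{equation}

On the other hand, the function $k\mapsto\dim (fA)_k$ is either zero, or is
unimodal and symmetric about $(j+a)/2$, by the hypothesis and
Lemma~\ref{dual}(ii). We have $(n-1)+(n-1+\eta)\le j+a$, so $n-1+\eta$ is at
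least as close to $(j+a)/2$ as $n-1$ is. With \eqref{musize} this gives
\[
\mu_{n-1+\eta}\ge\dim (fA)_{n-1+\eta}\ge\dim (fA)_{n-1}
\ge\mu_{n-1}-\binom\nu3 .
\]
This contradicts \eqref{toomuch}, and the Proposition is proved.
\end{proof}

\section{Hilbert functions $H=(1,4,\ldots ,4,1)$}

We first combine the results of the previous section to obtain the lower
bound \eqref{intro2}, under an induction hypothesis (Lemma~\ref{key}). We
then prove the SI condition (Theorem~\ref{main}) and draw its consequences.

\begin{lemma}\label{key}
Let $A=R/I$ be a GA algebra of socle degree $j$ and Hilbert function $H$.
Assume that every GA quotient of $R$ of socle degree less than $j$ has a
unimodal Hilbert function. Let $n\ge 0$ satisfy $2n\le j+2$ and $e_{n+1}>0$.
Then
\[
\Delta H_n\ge\binom{n+2}{2}-\binom{n+2-e_{n+1}}{2}>0 .
\]
\end{lemma}
\begin{proof}
Put $\delta=\delta_{n+1}=n+2-e_{n+1}$, so that $\delta\le n+1$. The second
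inequality is clear. Since $\dim R_n-\dim R_{n-1}=\binom{n+2}{2}$, the first
is equivalent to
\begin{equation}\label{goal}
\dim I_n-\dim I_{n-1}\le\binom\delta2 .
\end{equation}
We may assume $I_n\ne 0$. Take the sheaf $\cG$ of
Proposition~\ref{eprop}(ii) for $t=n+1$, and put $P_i=H^0(\cG (i))$. For
$i\le n+1$ we identify $P_i$ with its image in $R_i$. Thus $I_i\subset P_i$
and $R_1P_{i-1}\subset P_i$.

Let $a$ be the least integer with $P_a\ne 0$, so $a\le n$, and choose
$0\ne f\in P_a$. The section $f$ gives an inclusion $\cO (-a)\subset\cG$.
Since $\cG$ is reflexive, the saturation of this subsheaf is a line bundle
$\cO (-a')$ with $a'\le a$. The minimality of $a$ forces $a'=a$, so
$\cO (-a)$ is already saturated. Hence
\[
\cQ=\bigl(\cG/\cO (-a)\bigr)(n+1)
\]
is torsion-free and generically generated. Set
\[
d=n+2-a\ge 2,\qquad \nu=\deg\cQ (1)=\delta-d .
\]
By Lemma~\ref{sections}, $\nu\ge 0$. As $d+\nu=\delta\le n+1$, we have
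$a\ge 1$.

Let $q_k=\dim (P_k/fR_{k-a})$. Line bundles on $\mathbb P^3$ have no $H^1$,
so $q_k=h^0(\cQ (k-n-1))$. Lemma~\ref{sections} therefore gives
\[
q_{n-i}-q_{n-i-1}\le\binom{\nu-i}{2}\quad\text{for } i\ge 0.
\]
Taking $i=0$, and noting that $n-a=d-2$, we obtain
\begin{equation}\label{Pdiff}
\dim P_n-\dim P_{n-1}\le\binom d2+\binom\nu2 .
\end{equation}
Summing over $1\le i\le d-2$, and noting that $q_{n-d+1}=q_{a-1}=0$, we
obtain
\begin{equation}\label{qbound}
q_{n-1}\le\sum_{i=1}^{d-2}\binom{\nu-i}{2}\le\binom\nu3 .
\end{equation}

Now let $W=P_{n-1}/I_{n-1}\subset A_{n-1}$. Since $R_1W\subset P_n/I_n$, the
inequality \eqref{Pdiff} gives
\[
\dim I_n-\dim I_{n-1}\le\binom d2+\binom\nu2+\dim W-\dim R_1W .
\]
But $\binom\delta2=\binom d2+\binom\nu2+d\nu$. So \eqref{goal} will follow
once we show that $\dim W-\dim R_1W\le d\nu$.

\smallskip
{\bf Case $d=2$.} Here $a=n$, so $W=0$.

\smallskip
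{\bf Case $d\ge 3$, $\nu\ge d$.} By \eqref{qbound},
\[
\dim W\le\binom d3+q_{n-1}
\le\sum_{i=1}^{d-2}\left[\binom{i+1}{2}+\binom{\nu-i}{2}\right]
\le (d-2)\binom{\nu+1}{2},
\]
since $i+1$ and $\nu-i$ are nonnegative and have sum $\nu+1$. So
Proposition~\ref{shrink}(i) applies.

\smallskip
{\bf Case $d\ge 3$, $\nu<d$.} The space $W$ contains $(fA)_{n-1}$, with
codimension at most $q_{n-1}\le\binom\nu3$. If $f\notin I$, then $R/(I:f)$ is
a GA algebra of socle degree $j-a<j$, so its Hilbert function is unimodal by
assumption. So Proposition~\ref{shrink}(ii) applies.

\smallskip
These cases are exhaustive, and the Lemma follows.
\end{proof}

\begin{theorem}\label{main}{\sc The SI condition in embedding dimension four.}
Let $A$ be a standard graded Artinian Gorenstein algebra over an arbitrary
field, with Hilbert function $H=(1,h_1,\ldots ,h_j=1)$ and $h_1\le 4$. Then
\begin{enumerate}[i.]
\item $H$ is unimodal;
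\item $\Delta H_{\le j/2}$ is an $O$-sequence.
\end{enumerate}
\end{theorem}
\begin{proof}
After extending the field we may write $A=R/I$, with $K$ algebraically
closed. The symmetry of $H$ gives
\begin{equation}\label{anti}
\Delta H_{j+1-n}=-\Delta H_n\quad\text{for all } n.
\end{equation}

We prove (i) by induction on $j$. For $j\le 1$ there is nothing to show. Let
$1\le n\le j/2$. If $e_{n+1}>0$, then $\Delta H_n>0$ by Lemma~\ref{key}. If
$e_{n+1}=0$, then $e_t=0$ for all $t\ge n+1$, by
Proposition~\ref{eprop}(iii). For $n+1\le t\le j+1-n$, both $t$ and $j+2-t$
are at least $n+1$, so $\Delta^2H_t\le 0$ by Proposition~\ref{eprop}(i).
Summing over these $t$ gives $\Delta H_{j+1-n}\le\Delta H_n$, and then
\eqref{anti} gives $\Delta H_n\ge 0$. This proves (i). In particular, the
assumption in Lemma~\ref{key} about smaller socle degrees always holds.

We turn to (ii). Let $k=\lfloor j/2\rfloor$. By (i) and \eqref{anti},
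$\Delta H_{k+1}\le 0$. Since $2(k+1)\le j+2$, Lemma~\ref{key} with $n=k+1$
shows that $e_{k+2}=0$. Hence
\begin{equation}\label{vanish}
e_t=0\quad\text{for all } t\ge k+2 .
\end{equation}
Let $1\le n\le k-1$, and put $e=e_{n+1}$, so that $0\le e\le n+2$. We have
$j+1-n\ge k+2$. So Proposition~\ref{eprop}(i) for $t=n+1$, together with
\eqref{vanish}, gives
\begin{equation}\label{upper}
\Delta H_{n+1}\le\Delta H_n+e .
\end{equation}
Put $c=\binom{n+2}{2}-\binom{n+2-e}{2}$. Then $\Delta H_n\ge c$: this is (i)
when $e=0$, and it is Lemma~\ref{key} when $e>0$.

If $e\le n$, then $c=\sum_{i=n-e+1}^n\binom{i+1}{i}$, so $c^{(n)}=c+e$. If
$e$ is $n+1$ or $n+2$, then $c=\binom{n+2}{n}$, so $c^{(n)}=c+n+2$. In either
case $c^{(n)}\ge c+e$. The function $u\mapsto u^{(n)}$ is strictly increasing
and integer valued. Therefore, by \eqref{upper},
\[
(\Delta H_n)^{(n)}\ge c^{(n)}+(\Delta H_n-c)\ge\Delta H_n+e
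\ge\Delta H_{n+1}.
\]
The entries of $\Delta H_{\le j/2}$ are nonnegative by (i), so it is an
$O$-sequence by Theorem~\ref{MacGr}(i).
\end{proof}

\begin{example}
The sequence $H=(1,4,10,20,35,39,44,39,35,20,10,4,1)$ is a symmetric,
unimodal $O$-sequence. It has $h_4=35$, so it lies outside the range in which
\cite{IS,MNZ1} prove the SI condition. Here
$\Delta H_{\le 6}=(1,3,6,10,15,4,5)$ and $4^{(5)}=4$. By Theorem~\ref{main},
$H$ is not a Gorenstein sequence over any field.
\end{example}

An Artinian algebra $A$ has the \emph{weak Lefschetz property} if there is a
linear form $\ell$ such that every map $\ell:A_i\to A_{i+1}$ has maximal
rank.

\begin{corollary}\label{classify}
Let $K$ be an infinite field, and let $H=(1,h_1,\ldots ,h_j)$ be a sequence
of positive integers with $h_1\le 4$. These conditions are equivalent:
\begin{enumerate}[i.]
\item $H$ is a Gorenstein sequence over $K$.
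\item $H$ is an SI sequence.
\item $H$ is the Hilbert function of a GA algebra over $K$ that has the weak
Lefschetz property.
\end{enumerate}
In particular, the set of Gorenstein sequences with $h_1\le 4$ is the same
over all infinite fields.
\end{corollary}
\begin{proof}
Theorem~\ref{main} shows that (i) implies (ii). The implication from (ii) to
(iii) is Harima's existence theorem \cite{Ha}; see also \cite{MN}. Evidently
(iii) implies (i).
\end{proof}

Thus for $h_1=4$ the scheme $\PGOR (H)$ of \cite{IS}, which parametrizes the
GA quotients of $R$ with Hilbert function $H$, is nonempty exactly when $H$
is an SI sequence.

\begin{corollary}\label{higher}
Let $S$ be a standard graded Gorenstein algebra over an arbitrary field, of
any Krull dimension and of codimension at most four. Then the $h$-vector of
$S$ is an SI sequence, and in particular it is unimodal.
\end{corollary}
\begin{proof}
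Extend the field to an infinite one, and divide $S$ by a maximal regular
sequence of linear forms. The quotient is a GA algebra of embedding dimension
at most four, whose Hilbert function is the $h$-vector of $S$. Now apply
Theorem~\ref{main}.
\end{proof}

\end{document}
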